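\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\def\O{\mathcal{O}}
\def\ball{\mathcal{B}}
\def\home{\operatorname{home}}

\title{Optimal Strong-Diameter Decompositions and Multicuts\\ for Graphs Excluding a Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $K_r$-minor-free graph has a random partition into clusters of \emph{strong} diameter at most $\Delta$ in which an edge of length $l$ is cut with probability $\O(\ln r)\cdot l/\Delta$. This is optimal. The bound was known for weak diameter; for strong diameter the best bound in terms of $r$ was $\O(r)$, even for graphs of treewidth $r$. For bounded treewidth our partition can be sampled in expected polynomial time. The structure behind the proof also gives strong sparse covers with constant padding and polynomial sparsity, and it extends the $\O(\ln r)$ max-flow min-multicut theorem to vertex-capacitated region intersection graphs over $K_r$-minor-free graphs.
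\end{abstract}

\section{Introduction}

Consider a capacitated graph with source-sink pairs. A \emph{multicut} is a set of edges that separates every pair. Its capacity is at least the value of any multicommodity flow between the pairs, and the ratio between the two optima is the \emph{multiflow-multicut gap}. The usual way to bound the gap is to read a fractional multicut as edge lengths, and then to cut the graph cheaply into clusters of small diameter.

The diameter of a cluster can be measured in the whole graph (\emph{weak diameter}) or in the subgraph that the cluster induces (\emph{strong diameter}). The second guarantee is harder to get. It is the one needed when each cluster must be spanned by its own shallow tree. We say that a random partition into clusters of diameter at most $\Delta$ has \emph{loss} $\beta$ if every edge $e$ is cut with probability at most $\beta\, l(e)/\Delta$.

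For general graphs with $k$ pairs the gap is $\Theta(\ln k)$ \cite{GVY}. For $K_r$-minor-free graphs and weak diameter, the loss was brought down from $\O(r^3)$ \cite{KPR} to $\O(r^2)$ \cite{FT} and $\O(r)$ \cite{AGGNT}. Friedrich, Issac, Kumar, Mallek and Zeif \cite{FIKMZ} obtained $\O(\ln r)$ for treewidth $r$. Their theorem was extended to padded decompositions in \cite{FFIKLMZ}, and then to all $K_r$-minor-free graphs by Conroy and Filtser \cite{CF}. Expanders show that $\Omega(\ln r)$ is necessary \cite{GVY}.

These three logarithmic bounds hold for weak diameter only. For strong diameter, the best loss we know of is $\O(r)$, due to Filtser \cite{Fil19}. For treewidth $r$ there is also the bound $\O(\ln r+\ln\ln n)$ \cite{AGGNT}. Conroy and Filtser name this exponential gap, for padded decompositions, as the main question left open by their work. We close the gap for the probability of cutting an edge. Throughout, $r\ge2$.

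\begin{theorem}\label{thm:main}
Let $G$ be a $K_r$-minor-free graph with edge lengths $l\ge0$, and let $\Delta>0$. There is a random partition of $G$ into clusters of strong diameter at most $\Delta$ that has loss $\O(\ln r)$. Hence, for any capacities $c$, some such partition cuts edges of total capacity $\O(\ln r)\sum_e c(e)l(e)/\Delta$. For graphs of treewidth $r$ the partition can be sampled in expected polynomial time, with an exponent independent of $r$.
\end{theorem}

This strengthens the decomposition theorem of \cite{FIKMZ} from weak to strong diameter and from treewidth to excluded minors. It does not assert that whole balls are padded; see Section~\ref{sec:end}.

Our second result answers another question from \cite{CF}. Strong covers with constant padding were known only with sparsity exponential in $r$ \cite{Fil24}.

\begin{theorem}\label{thm:cover}
For every $K_r$-minor-free graph with edge lengths and every $t>0$, there is a family of clusters of strong diameter at most $17t$ such that every ball of radius $t$ lies in a cluster and every vertex lies in $r^{\O(1)}$ clusters.
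\end{theorem}

Finally, we extend the flow-cut theorem itself. A \emph{region intersection graph} over $G$ is the intersection graph of a family of connected vertex sets of $G$. Such graphs can be dense; string graphs are an example. Vertex weights $w$ define a metric by giving each edge $ab$ the length $(w_a+w_b)/2$.

\begin{theorem}\label{thm:rig}
Let $I$ be a region intersection graph over a $K_r$-minor-free graph. For any vertex weights, $I$ has $(\O(\ln r),\Omega(1))$-padded decompositions at every scale. For any vertex capacities and source-sink pairs in $I$, there are a multiflow of value $f$ and a vertex multicut of capacity $c$ with $f\le c\le\O(\ln r)\cdot f$.
\end{theorem}

The previous padding parameter was $\O(r^2)$, by Davies, Rz\k{a}\.zewski, Spalding-Jamieson and Walczak \cite{DRSW}. They conjecture $\O(\ln r)$ for graphs that exclude the $1$-subdivision of $K_r$ as an induced minor. Theorem~\ref{thm:rig} proves the case of region intersection graphs.

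\section{Preliminaries}

A random partition of weak diameter at most $\Delta$ is \emph{$(\beta,\delta)$-padded} if, for $0\le\gamma\le\delta$, each ball of radius $\gamma\Delta$ lies in one cluster with probability at least $e^{-\beta\gamma}$.

\begin{theorem}[\cite{CF}]\label{thm:CF}
(a) For every $\Delta>0$, a $K_r$-minor-free graph has a random partition of weak diameter at most $\Delta$ and loss $\O(\ln r)$, which can be sampled in polynomial time.
(b) Suppose a graph has clusters of weak diameter at most $\Delta$ such that each ball of radius $\Delta/\alpha$ lies in one of them and each vertex lies in at most $s$ of them. Then it has an $(\O(\alpha\ln s),1/(4\alpha))$-padded partition of weak diameter at most $\Delta$.
\end{theorem}

Tree decompositions are rooted. For a node $x$, let $B_x$ be its bag, and let $A_x$ be the intersection of $B_x$ with the parent's bag (empty at the root). The \emph{adhesion} is $\max_x|A_x|$. Let $\home(v)$ be the highest node whose bag contains $v$, and let $U_x$ be the set of vertices whose home is in the subtree of $x$. Every edge leaving $U_x$ ends in $A_x$. The \emph{torso} at $x$ is $G[B_x]$ with its intersection with each neighbouring bag made into a clique.

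\begin{theorem}[Gorsky, Seweryn and Wiederrecht \cite{GSW}]\label{thm:GSW}
There is $k=r^{\O(1)}$ such that every $K_r$-minor-free graph has a tree decomposition of adhesion at most $k$ with the following property. After deleting at most $k$ \emph{apices}, each torso is a union $G_0\cup\dots\cup G_p$ with $p\le k$, where $G_0$ is embedded in a surface of Euler genus at most $k$ and the \emph{vortices} $G_1,\dots,G_p$ are pairwise disjoint. Each vortex shares with $G_0$ exactly its \emph{boundary vertices} $z_1,\dots,z_q$, and has a path decomposition $Z_1,\dots,Z_q$ of width at most $k$ with $z_i\in Z_i$. The $z_i$ lie in this order on the boundary of a disc whose interior misses $G_0$, and the discs of different vortices are disjoint.
\end{theorem}

A \emph{walk system} on $G$ is a family of walks, called \emph{short}, that is closed under subwalks and reversal and contains all walks with at most one edge. Let $\|P\|$ be the least number of short walks whose concatenation is $P$, with $\|P\|=0$ for a one-vertex walk. Then
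\begin{equation}\label{eq:rough}
\max\{\|P\|,\ \|Q\|,\ \|P\|+\|Q\|-1\}\le\|PQ\|\le\|P\|+\|Q\|.
\end{equation}
More generally, a \emph{rough length} is a nonnegative integer function on walks that is invariant under reversal, vanishes on one-vertex walks and satisfies \eqref{eq:rough}. If we contract the classes of a partition into connected sets, the images of the short walks form a walk system on the quotient.

\section{Ordered Nets}

The next definition adapts the tree-ordered nets of \cite{FFIKLMZ}. We allow rough lengths, and we allow a center to lie outside the set it serves.

\begin{definition}
Let $G=(V,E)$ have a rough length. A \emph{net} is a finite sequence of \emph{entries} $(V_i,D_i,Y_i)$, where $V=V_1\supseteq V_2\supseteq\cdots$ and $D_i$ is a union of components of $G[V_i]$. In an ordinary entry, $Y_i$ is a single vertex of $G$, its \emph{center}. In a \emph{ghost} entry, $Y_i$ is any subset of $D_i$. For $v\in D_i$, let $\delta_i(v)$ be the least rough length of a walk from $Y_i$ to $v$ whose vertices after the first lie in $D_i$. Put $\delta_i=\infty$ elsewhere. We require that every $v$ has $\delta_i(v)\le2$ for some $i$.

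Given $M$, entry $i$ \emph{reaches} $v$ if $\delta_i(v)\le M$. The \emph{overlap} is the largest number of entries that reach one vertex. A vertex is \emph{exposed} if a ghost reaches it.
\end{definition}

We put $V_i=\emptyset$ after the last entry. Every net is normalized as follows. From each $D_i$ we delete the components contained in $D_j$ for an earlier entry $j$ with the same center; on them $\delta_j\le\delta_i$. We then discard the entries that reach nothing. Now entries with the same center have disjoint sets $D_i$, so to bound the overlap it suffices to count ghosts and distinct centers. Moreover, each center $y$ is of one of two kinds. It is \emph{inner} if it has one entry and $y\in D_i$. It is \emph{outer} if $y\notin V_i$ for all its entries. Let $\ball(y)$ consist of $y$ and all vertices reached by its entries. This set is connected.

\begin{theorem}\label{thm:net}
Fix a constant $M\ge4$.
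\begin{enumerate}[label=(\alph*)]
\item A graph with a rough length and a tree decomposition of width $k$ has a net with no ghosts and overlap $(k+2)^{\O(1)}$.
\item A $K_r$-minor-free graph with a walk system has a partition into \emph{parts}, each the vertex set of a short walk, whose quotient has a list of $r^{\O(1)}$ nets of overlap $r^{\O(1)}$. Each part is exposed in at most half of these nets.
\end{enumerate}
\end{theorem}

We prove this in Sections~\ref{sec:tw} and~\ref{sec:minor}.

\section{Multicuts and Sparse Covers}

\begin{lemma}\label{lem:cover}
A $K_r$-minor-free graph with a walk system has a family of clusters with the following properties. Each vertex is in $r^{\O(1)}$ clusters. Any two vertices of a cluster are joined inside it by a walk $P$ with $\|P\|\le17$. For each $v$, one cluster contains all short walks from $v$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:net}(b) with $M=4$. For each center $y$ of each net, the union of the parts in $\ball(y)$ is a cluster. From any of its vertices we get to the part $y$ by crossing at most four parts and following at most four short walks. This gives the bound $8+1+8$.

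Given $v$, take a net in which its part is not exposed. Let $Z$ be the set of parts that meet short walks from $v$, and let $i$ be the last index with $Z\subseteq V_i$. Some $u\in Z$ is not in $V_{i+1}$, so $\delta_j(u)\le2$ for some $j\le i$. Since $Z$ is connected, $Z\subseteq D_j$, and $\delta_j\le4$ on $Z$. Entry $j$ reaches the part of $v$, so it is not a ghost.
\end{proof}

Theorem~\ref{thm:cover} follows by deleting the edges longer than $t$ and calling a walk short if its length is at most $t$.

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Fix $t>0$ and call a region \emph{light} if its weight is at most $2t$. Any other region is alone in its ball of radius $t$, and we make it a cluster. In the underlying graph keep only the vertices and edges inside light regions. Call a walk short if it is a concatenation of walks inside light regions of total weight at most $3t$. Choose a vertex $v_a$ in each light region $a$, and replace each cluster $C$ of Lemma~\ref{lem:cover} by $\{a:v_a\in C\}$.

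If $a$ is light and $b$ is within distance $t$ of it, then $b$ is light and a short walk joins $v_a$ to $v_b$. So each ball of radius $t$ lies in a cluster. The clusters have weak diameter at most $17\cdot3t+2t$. Theorem~\ref{thm:CF}(b) now gives the padded decomposition.

By LP duality there are weights $w\ge0$ of cost $f$ such that every source-sink path has weight at least $1$. Take a padded partition of diameter $1/2$. Delete $a$ if $w_a\ge1/4$ or if the ball of radius $w_a$ around $a$ is split. This has probability $\O(\ln r)\,w_a$. The heavier end of every edge between clusters is deleted. So a pair that is still connected lies in one cluster and is joined in $I$ by a path of weight less than $3/4$, which is impossible.
\end{proof}

\section{Overview of the Algorithm}

Call a graph \emph{$\beta$-decomposable} if for every $\Delta$ it has a random partition of strong diameter at most $\Delta$ and loss $\beta$. We prove Theorem~\ref{thm:main} by repeatedly improving $\beta$.

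\begin{theorem}\label{thm:step}
If $G$ is $K_r$-minor-free and all its subgraphs are $\beta$-decomposable, then $G$ is $(\beta/2+\O(\ln r))$-decomposable.
\end{theorem}

The algorithm removes clusters in rounds, and a round has three phases. Phase 1 uses the hypothesis to cut the graph into \emph{cells} whose weak diameter is much smaller than their strong diameter, and builds a net on the cells. Phase 2 scores each entry at each vertex by how much closer it comes to that vertex than the earlier entries did. Phase 3 takes the vertices of large score as a cluster.

Such a cluster contains the shortest paths from its center, and this gives strong diameter. Its boundary follows the expensive cell boundaries only where an earlier entry is already close. The scores at a vertex telescope, so these places account for a small fraction of the total. The exponential weights are related to the exponential shifts of \cite{MPX}, and the telescoping to the analysis in \cite{FRT}.

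\section{The Algorithm}

Let $m=50000$ and $M=5m+1$. Let $s=r^{\O(1)}$, $s\ge3$, bound the overlap in Theorem~\ref{thm:net}, and put
\[
\lambda=\ln s,\qquad\Lambda=(m+2)\lambda,\qquad\varepsilon=s^{-2m}.
\]
Scale the lengths so that $\Delta=40m$, and delete all edges longer than $1$. We repeat the following round on the remaining graph $H$ until it is empty.

\medskip\noindent\textbf{Phase 1. Growing Cells.}
Partition $H$ by Theorem~\ref{thm:CF}(a) into sets of weak diameter at most $1$. Using the hypothesis, partition each set into \emph{pieces} of strong diameter at most $m$. Call a walk of $H$ short if its length is at most $1$. Contract the pieces, apply Theorem~\ref{thm:net}(b), and choose one of its nets uniformly at random.

A \emph{cell} is the union of the pieces in a part. It consists of the pieces met by one short walk, so it has weak diameter at most $3$ in $H$ and strong diameter at most $3m$. An edge $e$ joins different cells with probability at most $\rho\,l(e)$, where
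\begin{equation}\label{eq:rho}
\rho=\O(\ln r)+\beta/m .
\end{equation}
We identify sets of cells with their unions.

\medskip\noindent\textbf{Phase 2. Scoring Entries.}
Form $H^+$ by adding a \emph{hub} for each cell, joined to all vertices of the cell by edges of length $2$. For a union of cells $Z$, let $Z^+$ be $Z$ with its hubs. If $Y_i$ is an inner center, fix one vertex of this cell as the \emph{source} of entry $i$. Otherwise all vertices of $H$ in $Y_i$ are sources. For $v\in D_i^+$, let $d_i(v)$ be the least length of a path in $H^+$ from a source to $v$ whose vertices after the first lie in $D_i^+$. Put $d_i=\infty$ elsewhere. Define
\[
K_i(v)=\max\{s^{-d_i(v)}-\varepsilon,\,0\},\qquad
W_i(v)=s^{-m}+\sum_{j\le i}K_j(v),\qquad
p_i(v)=\ln\frac{W_i(v)}{W_{i-1}(v)} .
\]
Call $v$ \emph{$i$-heavy} if $W_{i-1}(v)\ge s^{-19}$.

We need two comparisons. Let $v$ be a vertex or the hub of a cell $P$. If $\delta_i(P)\le2$ then $d_i(v)\le14$, using two short walks and three hubs. If $d_i(v)<2m$ then $\delta_i(P)\le M$. Indeed, the hubs divide the path into at most $m/2+1$ paths of $H$, and one of length $x$ splits into at most $2x+1$ short walks. In particular, at most $s$ of the numbers $K_i(v)$ are nonzero.

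\begin{lemma}\label{lem:scores}
\begin{enumerate}[label=(\alph*)]
\item If an edge $uv$ of length $l$ lies in $V_i^+$, then $W_j(u)\le e^{\lambda l}W_j(v)$ for all $j\le i$.
\item If $v\in V_i^+$ is within distance $5$ in $H^+$ of a vertex outside $V_i^+$, then $v$ is $i$-heavy.
\item $(m-14)\lambda\le\sum_ip_i(v)\le\Lambda$. The indices $i$ for which $v$ is $i$-heavy contribute at most $21\lambda$.
\item If $u\in D_i^+$ lies on a path attaining $d_i(v)$, then $p_i(u)\ge p_i(v)$.
\item For an edge $uv$ of $H$ of length $l$, we have $\sum_{i:\,u,v\in V_i}\max\{p_i(u)-p_i(v),0\}\le3\lambda\Lambda l$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $j\le i$ and $K_j(u)>0$, then $v\in D_j^+$ and $d_j(v)\le d_j(u)+l$. Hence
\begin{equation}\label{eq:K}
K_j(u)\le e^{\lambda l}K_j(v)+(e^{\lambda l}-1)\varepsilon .
\end{equation}
Sum over the at most $s$ such indices and use $s\varepsilon\le s^{-m}$.

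(b) Take such a path of length at most $5$, and let $j<i$ be the last index for which it lies in $V_j^+$. It contains a vertex $u\notin V_{j+1}^+$. Some entry $j'\le j$ has $d_{j'}(u)\le14$, so $W_j(u)\ge s^{-14}$. By (a), $W_{i-1}(v)\ge W_j(v)\ge s^{-19}$.

(c) The sums telescope. The sequence $W_i(v)$ increases from $s^{-m}$ to a value between $s^{-14}$ and $s+1\le s^2$.

(d) We may assume $K_i(v)>0$. With $x=d_i(v)-d_i(u)$ we have $K_i(u)\ge e^{\lambda x}K_i(v)$, while $W_{i-1}(u)\le e^{\lambda x}W_{i-1}(v)$ by (a). Now use $p_i=\ln(1+K_i/W_{i-1})$.

(e) Only the at most $s$ indices with $K_i(u)>0$ matter. By \eqref{eq:K}, (a) and $W_{i-1}\ge s\varepsilon$,
\[
\frac{K_i(v)}{W_{i-1}(v)}\ge e^{-2\lambda l}\frac{K_i(u)}{W_{i-1}(u)}-\frac{\lambda l}{s}.
\]
The function $\ln(1+x)$ is concave and $1$-Lipschitz for $x\ge0$, so $p_i(v)\ge(1-2\lambda l)p_i(u)-\lambda l/s$. The sum is therefore at most $2\lambda l\Lambda+\lambda l$.
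\end{proof}

\noindent\textbf{Phase 3. Growing Clusters.}
Choose $\sigma$ uniformly in $[1/s,\,1/s+\Lambda]$ and put $X_i=\{v:p_i(v)>\sigma\}$. For a center $Y$, the set $S(Y)$ contains the following, for all entries $i$ with center $Y$:
\begin{itemize}
\item the vertices of $H$ in $X_i$;
\item every cell whose hub lies in $X_i$ and is $i$-heavy;
\item the cell $Y$, if it is outer and $X_i\ne\emptyset$.
\end{itemize}
Note that $S(Y)\subseteq\ball(Y)$. Colour the centers with $\chi$ colours so that centers of one colour have disjoint sets $\ball(Y)$. The number $\chi$ is fixed in advance, and $\chi=|V(G)|$ always suffices. Choose a colour uniformly at random, make its nonempty sets $S(Y)$ clusters, and remove them from $H$.

\begin{lemma}\label{lem:diam}
Every set $S(Y)$ has strong diameter at most $\Delta$.
\end{lemma}
\begin{proof}
Let $v\in X_i$ be a vertex of $H$ or an $i$-heavy hub, and take a path attaining $d_i(v)$. By Lemma~\ref{lem:scores}(d) it lies in $X_i$, apart from its first vertex when $Y$ is outer.

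Suppose the path goes from $u$ to $u'$ through a hub, at cost $4$. There is a path of length at most $3$ from $u$ to $u'$ in $H$. That path must leave $V_i$, since otherwise it would lie in $D_i$ and be a shortcut. By Lemma~\ref{lem:scores}(b) the hub is $i$-heavy, so its cell is in $S(Y)$.

Thus every hub $z$ on our path has $K_i(z)>W_{i-1}(z)/s\ge s^{-20}$, which gives $2\le d_i(z)<20$. Hubs are at least $4$ apart, so there are at most five. Replace each by a path of length at most $3m$ inside its cell. This shows that every vertex of $S(Y)$ is within distance $2m+15m$ of a source in $H[S(Y)]$. Two sources are within distance $3m$ there, so the diameter is at most $37m$.
\end{proof}

We bound the cost in Section~\ref{sec:cost}, after constructing the nets.

\section{Bounding the Overlap for Bounded Treewidth}\label{sec:tw}

We use the cores and ranks of \cite{FIKMZ}, in a form that tolerates rough lengths and large bags. Let $G$ have a rough length and a tree decomposition of adhesion at most $k$, where $k\ge1$. We assign vertices to nodes in $k$ iterations. Some nodes $x$ \emph{fire} and receive a set $Y_x\subseteq A_x$; for the others $Y_x=\emptyset$. A vertex of $A_x$ is \emph{live at $x$} if it is unassigned and does not yet belong to $Y_z$ for $z=x$ or an ancestor $z$ of $x$.

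In iteration $j$ we visit the nodes from the top down. Node $x$ fires if some vertex was live at $x$ when the iteration began, and all such vertices are still live at $x$. Then $x$ gets \emph{rank} $j$, and we do the following.
\begin{enumerate}
\item Let $Y_x$ be the set of vertices live at $x$.
\item Let $\Omega_x$ be $U_x$ without the vertices already assigned to proper ancestors of $x$.
\item Let the \emph{core} $C_x$ be the set of ends of walks $P$ from $Y_x$ with $\|P\|\le2$ whose vertices after the first lie in $\Omega_x$. Assign the unassigned vertices of $C_x\setminus Y_x$ to $x$.
\end{enumerate}
Every nonempty set of live vertices shrinks in each iteration, so in the end nothing is live. Let $R_x$ be the set of vertices with home $x$ that were never assigned. Let $\pi(v)$ be the node to which $v$ is assigned, or $\home(v)$ if there is none. It is $\home(v)$ or an ancestor of it. Let $D_x$ be the set of $v$ with $\pi(v)$ in the subtree of $x$. If $x$ fires, then $C_x\setminus Y_x\subseteq D_x\subseteq\Omega_x$.

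Say that $x$ \emph{$q$-threatens} $v\in D_x$ if there is a walk $P$ from $Y_x\cup R_x$ to $v$ with $\|P\|\le q$ whose vertices after the first lie in $D_x$. Let $f(q)$ be the largest number of nodes that $q$-threaten one vertex, so $f(-1)=0$.

\begin{lemma}\label{lem:threat}
$f(q)\le k(6k^2)^{q+1}$.
\end{lemma}

The proof uses the following description of how walks pass a node that fires.

\begin{claim}\label{cl:cross}
Let $z$ have rank $j$, and let $x$ be a proper ancestor such that no node on the path from $x$ to $z$ has rank less than $j$.
\begin{enumerate}[label=(\roman*)]
\item Let $w\in A_z$. If $w\in Y_x$, or if $w\in U_x$ was not assigned to a proper ancestor of $x$ before iteration $j$, then $w\in Y_z$.
\item If $x$ has rank $j$, then $C_x\cap U_z=\emptyset$.
\end{enumerate}
\end{claim}
\begin{proof}
(i) No node on the path fires before iteration $j$. In both cases, no proper ancestor of $x$ took $w$ before iteration $j$, either by assignment or into its set $Y$. So $w$ is live at $z$ when that iteration begins.

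(ii) Otherwise $C_x$ contains some $w\in A_z$, and $w\in Y_z$ by (i). But $w$ is not live at $z$ after $x$ fires.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:threat}]
Fix $v$. The nodes that $q$-threaten $v$ lie on the path $\Pi$ from the root to $\home(v)$. Fix a walk $P_x$ for each such node $x$. For $z\in\Pi$ strictly below $x$, the \emph{tail of $P_x$ at $z$} is the portion from its last vertex $w$ in $A_z$ to $v$. After $w$ it stays in $U_z$. Call $x$ \emph{long at $z$} if the tail has rough length at least $2$. In that case, by \eqref{eq:rough}, either $x$ $(q-1)$-threatens $w$ or $w\in Y_x$. For a given $w$, the latter holds for at most one ancestor of $z$ per iteration. So at most
\[
b=k\,(f(q-1)+k)
\]
nodes are long at any fixed $z$.

A \emph{$j$-interval} is a subpath $I$ of $\Pi$ that has no node of rank less than $j$ and either ends at $\home(v)$ or is followed directly by a node $z^+$ of rank less than $j$. Let $g_j$ be the largest number of threatening nodes in a $j$-interval. We show that
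\begin{equation}\label{eq:g}
g_j\le g_{j+1}+2b+2\qquad(1\le j\le k).
\end{equation}
If $I$ has no node of rank $j$, it is a $(j+1)$-interval. Otherwise, call a node $z\in I$ of rank $j$ \emph{close} if some walk of rough length at most $1$ leads from $Y_z$ through $\Omega_z$ to $v$.

If $z$ is not close, then every threatening $x\in I$ above $z$ is long at $z$. Indeed, the tail of $P_x$ starts in $Y_z$ by Claim~\ref{cl:cross}(i). It continues in $D_x\cap U_z$. By Claim~\ref{cl:cross}(ii), no vertex of this set is assigned above $z$ when $z$ fires, so the set lies in $\Omega_z$.

Let $z$ be the last node of rank $j$ in $I$. If $z$ is not close, at most $b$ threatening nodes of $I$ lie above it, and the nodes below it form a $(j+1)$-interval. This gives \eqref{eq:g}.

Now suppose that $z$ is close. The previous node $z'$ of rank $j$ in $I$, if there is one, is not close by Claim~\ref{cl:cross}(ii). So at most $b$ threatening nodes lie above $z'$. The nodes strictly between $z'$ and $z$ (or all nodes of $I$ above $z$) form a $(j+1)$-interval. It remains to consider a threatening $x\in I$ below $z$. As $v\in C_z$, the node $\pi(v)$ has rank at most $j$. As $v\in D_x$, this node lies beyond $I$, so $z^+$ exists. We show that $x$ is long at $z^+$.

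Let $w$ be the first vertex of the tail at $z^+$. We claim that $w\in\Omega_z$ and that $w$ is still unassigned after iteration $j$. If $w\in D_x$, this holds because $D_x\subseteq\Omega_z$ and $\pi(w)$ is a node of $I$ below $z$. If $w\in Y_x$, then $w$ is live at $x$ after iteration $j$. So it is unassigned, and it is not in $A_z$, as it would then be in $Y_z$. Hence $w\in\Omega_z$ here too. The rest of the tail lies in $D_x\subseteq\Omega_z$. If the tail had rough length at most $1$, we could walk from $Y_z$ to $v$ and back along the tail. Then $w\in C_z\setminus Y_z$ would have been assigned, a contradiction. This proves \eqref{eq:g}.

No node of a $(k+1)$-interval fires. Suppose a threatening node $x$ and its child $z$ both lie in it. Then $P_x$ contains a vertex of $D_x\cap A_z$. This vertex lies in $R_x$ and is still live at $z$ at the end, which is impossible. So $g_{k+1}\le1$. Since $\Pi$ is a $1$-interval, $f(q)\le1+k(2b+2)$, and therefore $f(q)+k\le6k^2(f(q-1)+k)$.
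\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}(a)]
Visit the nodes in preorder, with $V_i$ always the set of vertices not yet removed. At $x$, create an entry with $D_i=D_x$ for each center in $Y_x\cup R_x\subseteq B_x$, and then remove $\pi^{-1}(x)$. The set $D_x$ is a union of components of the remaining graph, because there is no edge between $U_x$ and $U_{x'}$ for incomparable $x,x'$. Each vertex of $\pi^{-1}(x)$ has $\delta_i\le2$ for one of these entries. The overlap is at most $(k+1)f(M)$, where Lemma~\ref{lem:threat} is used with adhesion $k+1$.
\end{proof}

\section{Bounding the Overlap for Excluded Minors}\label{sec:minor}

We first contract short walks so that any few consecutive layers of a torso have small treewidth. The next lemma is a version of the tripod decomposition of \cite{DJMMUW} for walks that need not form a tree.

\begin{lemma}\label{lem:tripod}
Let $\Gamma$ be a connected graph of Euler genus $g$ with a vertex $o$. For each $v\ne o$, let $Q_v$ be a walk in $\Gamma-o$ from $v$ to a neighbour of $o$. Suppose its vertex sequence is divided into consecutive \emph{blocks}, numbered from the end at $o$. Then $\Gamma-o$ has a partition with the following properties.
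\begin{enumerate}[label=(\roman*)]
\item Each class is the vertex set of a subwalk of a block. We call the number of this block its \emph{level}.
\item No two classes with more than one vertex are adjacent.
\item The quotient has a tree decomposition with $\O(g+1)$ classes of each level in each bag.
\end{enumerate}
\end{lemma}
\begin{proof}
An \emph{ear} of a vertex set $J$ is a walk with both ends in $J$ and a nonempty interior outside $J$. We use the following procedure twice, each time with a goal and a notion of \emph{useful} ear. It starts with a useful ear whose interior runs along at most two walks $Q_v$, and repeats two steps.
\begin{itemize}
\item \emph{Trim.} While an interior position other than the first and last has a neighbour in $J$, use that edge to split the ear in two, and keep a useful one.
\item \emph{Cut.} Make the first interior vertex a class. Make another class, if nonempty, from the positions between the second interior position and the end of its block, stopping before the last interior position. Add both classes to $J$. Unless the goal is reached, continue with a useful ear contained in the rest of the walk.
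\end{itemize}
One run creates $\O(1)$ classes of each level. After trimming, the vertices of the second class have no neighbour in the old set $J$. So they differ from the first vertex, and they are not adjacent to earlier classes in $J$.

\emph{Removing the genus.} Embed $\Gamma$ cellularly in a surface $\Sigma$ of Euler genus $g$, and start with $J=\{o\}$. The set $J$ stays connected. Let $L$ be the subspace of $H_1(\Sigma;\mathbb Z_2)$ spanned by the cycles of $\Gamma[J]$. A walk with both ends in $J$ determines an element of $H_1/L$, by closing it inside $J$. An ear is useful if this element is nonzero, and the goal is to enlarge $L$. The element is additive under splitting, so both steps find a useful ear.

If $L\ne H_1$, there is an ear to start with. To see this, join each $v$ to $J$ along $Q_vo$, stopping at the first vertex of $J$. Each edge $uv$ then extends to a walk with both ends in $J$. Summing these walks over the edges of a cycle gives that cycle modulo $L$, so one of them is a useful ear. After at most $g$ runs, $L=H_1$. The complement of a regular neighbourhood of $\Gamma[J]$ is then a union of discs, so $\Gamma/J$ is planar.

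\emph{The planar case.} Draw $\Gamma/J$ inside a triangle $a_1a_2a_3$, where $a_1$ is the contracted set and $a_2,a_3$ are new vertices. In general we have a triangle whose corners are contracted sets of classes, and the vertices inside it are not yet in classes. Their neighbours are inside it or are corners.

If the inside is nonempty, triangulate it. For each vertex $v$ inside, its \emph{leg} follows $Q_v$ up to the first vertex adjacent to a corner. Colour $v$ by such a corner, and colour each corner by itself. Sperner's lemma gives an inner face $v_1v_2v_3$ with $v_j$ coloured $a_j$. We may assume that $v_1$ is not a corner. Make it a class, and put $T=\{v_1\}$.

For $j=1,2,3$, if $a_j$ is not yet adjacent to $T$, run the procedure with $J=T\cup\{a_j\}$. The goal is to make $J$ connected. An ear is useful if it leads from the component of $a_j$ to $T$. The walk from $a_j$ back along the leg of $v_j$ and on to $v_1$ contains such an ear. Only one vertex of the leg is adjacent to corners, and it can only be the first interior vertex of an ear. So (ii) is preserved, and at the end $a_j$ has exactly one neighbour in $J$. Replace $T$ by the connected set $J-a_j$.

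Now $T$ is adjacent to all three corners. Contract it, delete parallel edges, and recurse in the three new triangles. The recursion gives a tree decomposition whose bags consist of the classes in $a_1,a_2,a_3,T$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}(b)]
Take the decomposition of Theorem~\ref{thm:GSW}.

\emph{The parts.} Visit the nodes from the top down. At $x$, let $F_x$ be the set of vertices of $U_x$ that are not yet in parts. Call a vertex of $F_x\cap B_x$ \emph{plain} if it is neither an apex nor in a vortex. The \emph{trace} of a walk is its sequence of vertices in $B_x$, with immediate repetitions merged. It is a walk in the torso.

Let $\Gamma$ be the subgraph of $G_0$ on the plain vertices and all boundary vertices. Add the edges $z_iz_{i+1}$ along each vortex. Add a vertex $o$ joined to all boundary vertices and to one vertex of each component that has none. This graph is connected and has Euler genus $\O(k)$. A block is a single boundary vertex, or a trace of a short walk in $G[F_x]$ that has only plain vertices. Choose $Q_v$ with the least possible number $h(v)$ of blocks, and put $h=1$ on all vortex vertices.

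On the non-apex vertices of $F_x\cap B_x$, the function $h$ changes by at most $1$ along a torso edge. It also varies by at most $1$ on the trace of a short walk in $G[F_x]$ that avoids the apices. Indeed, such a trace is either a block, or it meets a vortex and has $h\le2$ throughout. On block number $j$ of $Q_v$ we have $h\in\{j-1,j\}$, and boundary vertices occur only in block number $1$.

Apply Lemma~\ref{lem:tripod}. A class with several vertices is the trace of a short walk in $G[F_x]$, and we make the vertex set of this walk a part. These parts are disjoint. If two of them met in $U_z$ for a child $z$, both traces would meet the clique $A_z$, contrary to (ii). All other vertices of $F_x\cap B_x$ become singleton parts.

Let $G'$ be the final quotient. Replacing vertices by their parts gives a tree decomposition of $G'$ of adhesion at most $k$, in which the parts made at $x$ have home $x$. The \emph{layer} of a non-apex part with home $x$ is $\lfloor h_0/2\rfloor$, where $h_0$ is the least value of $h$ on its trace. Let $T_x$ be the graph on these parts in which two are adjacent if their traces are adjacent in the torso. It has three properties.
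\begin{enumerate}[label=(P\arabic*)]
\item If two vertices of $T_x$ are joined in $G'$ by a path whose interior vertices have homes strictly below $x$, they are adjacent in $T_x$. Adjacent vertices differ by at most $1$ in layer.
\item Any $\nu$ layers of $T_x$ induce a graph of treewidth $\O(k^2\nu)$.
\item If two vertices of $T_x$ are joined by a walk of rough length at most $M$ that uses only vertices of $T_x$ and parts with homes below $x$, their layers differ by at most $3M$.
\end{enumerate}
Property (P1) follows from the definition of the torso. For (P2), replace each boundary vertex $z_i$ by $Z_i$ in the decomposition of Lemma~\ref{lem:tripod}(iii), as in \cite{DMW}. The edges $z_iz_{i+1}$ ensure that the result is a tree decomposition, and each bag has $\O(k^2)$ parts in each layer. For (P3), lift the walk to a concatenation of at most $2M+1$ short walks in $G[F_x]$. The value of $h$ changes by at most $1$ within each trace and between successive nonempty traces.

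\emph{The nets.} Run the construction of Section~\ref{sec:tw} on $G'$. From now on $A_x,Y_x,R_x,D_x$ and $f$ refer to $G'$. Put $\nu=2f(M)(k+1)(6M+1)=r^{\O(1)}$. We build one net for each residue $c$ modulo $\nu$. Visit the nodes in preorder, with $V_i$ the set of vertices not yet removed, and do the following at $x$.
\begin{enumerate}
\item Create an entry with $D_i=D_x$ for each center in $Y_x$ and each apex in $R_x$. Remove these apices and the vertices assigned to $x$.
\item Create a ghost whose set $Y_i$ consists of the vertices of $R_x$ with layer $c$ modulo $\nu$. Its set $D_i$ is what remains of $D_x$. Remove $Y_i$.
\item Let $R$ be the rest of $R_x$, and let $E_x$ be the union of the sets $D_z$ over the children $z$. Form a graph $H_x$ on $R$ by joining two vertices if some path between them has its interior in $E_x$. Give a walk of $H_x$ the least rough length of a walk in $G'[R\cup E_x]$ with the same ends whose trace on $R$ it is. This satisfies \eqref{eq:rough}. By (P1) and (P2), $H_x$ has treewidth $\O(k^2\nu)$. So part (a) gives it a net of overlap $s'=r^{\O(1)}$. Copy the entries of this net, removing $R$ in the order it prescribes. Replace each of its sets $D$ by the union of the components of the remaining graph that meet $D$.
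\end{enumerate}
In Step 3 the enlarged set still meets $R$ exactly in $D$. Walks of $H_x$ lift to walks of the same rough length, so every vertex has $\delta_i\le2$ for some entry. We therefore have a net.

Suppose an entry made at $x$ reaches $v$. Then $x$ $M$-threatens $v$. There are at most $f(M)$ such nodes, and they do not depend on $c$. Steps 1 and 2 make at most $2k+1$ entries at each. For an entry of Step 2 or 3, let $w$ be the last vertex of $R_x$ on its walk to $v$. Then $w=v$, or $w\in A_z$ for the child $z$ of $x$ towards $\home(v)$. This leaves at most $k+1$ choices of $w$, again independent of $c$.

In Step 3, the center is $w$ or reaches $w$ in $H_x$. So at most $(k+1)(s'+1)$ centers occur, and the overlap is $r^{\O(1)}$. In Step 2, (P3) shows that $c$ is within $3M$ of the layer of $w$, modulo $\nu$. So $v$ is exposed for at most $f(M)(k+1)(6M+1)=\nu/2$ values of $c$.
\end{proof}

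\section{Bounding the Total Weight of Cut Edges}\label{sec:cost}

\begin{lemma}\label{lem:round}
In one round, each vertex of $H$ is removed with probability at least $1/(4\chi)$, and each edge $e$ of $H$ is cut with probability at most $(6\lambda+126\rho/m)\,l(e)/\chi$.
\end{lemma}
\begin{proof}
With probability at least $1/2$ the cell of a given vertex $u$ is not exposed, and then all ghosts have $p_i(u)=0$. The entries with $p_i(u)>0$ have distinct centers, and there are at most $s$ of them. By Lemma~\ref{lem:scores}(c), the expected number of sets $S(Y)$ containing $u$, over the choice of $\sigma$, is at least
\[
\frac1\Lambda\sum_i\max\{p_i(u)-1/s,\,0\}\ge\frac{(m-14)\lambda-1}{(m+2)\lambda}\ge\frac12 .
\]
These sets have different colours, which proves the first statement.

Now fix the cells and the net, and let $e=uv$. If $u\in S(Y)$ and $v\notin S(Y)$, then one of the following holds for some entry $i$ with center $Y$.
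\begin{enumerate}
\item $u,v\in V_i$ and $p_i(v)\le\sigma<p_i(u)$.
\item $u\in X_i$ and $v\notin V_i$. Then $u$ is $i$-heavy by Lemma~\ref{lem:scores}(b).
\item The hub of the cell of $u$ is $i$-heavy and lies in $X_i$.
\item $Y$ is the cell of $u$, it is outer, and $X_i\ne\emptyset$. Then $X_i$ contains a neighbour of $Y$ by Lemma~\ref{lem:scores}(d). This neighbour is $i$-heavy, so $\sigma<21\lambda$.
\end{enumerate}
Sum the measure of the relevant values of $\sigma$ over all centers. Case 1 contributes at most $3\lambda\Lambda l(e)$ by Lemma~\ref{lem:scores}(e). Each other case contributes at most $21\lambda$ by Lemma~\ref{lem:scores}(c), and arises only if $u$ and $v$ lie in different cells. Add the same bounds with $u$ and $v$ exchanged, divide by $\Lambda$, and average over the cells. The expected number of sets $S(Y)$ that cut $e$ is at most $(6\lambda+126\rho/m)\,l(e)$. Each is chosen with probability $1/\chi$.
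\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Lemma~\ref{lem:diam} bounds the diameter. By Lemma~\ref{lem:round}, an edge is present for at most $4\chi$ rounds in expectation. So it is cut with probability at most $(24\lambda+504\rho/m)\,l(e)$. This bound also holds for the edges longer than $1$. Multiplying by $\Delta=40m$ and using \eqref{eq:rho}, the loss is at most
\[
960m\lambda+20160\rho=\O(\ln r)+\frac{20160}{50000}\,\beta\le\O(\ln r)+\beta/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $r\le n$, where $n=|V(G)|$. Every graph on at most $n$ vertices is $\O(\ln n)$-decomposable, in expected polynomial time \cite{Bar,MPX}. Apply Theorem~\ref{thm:step} to all subgraphs of $G$, and repeat. After $j=\O(1+\ln(\ln n/\ln r))$ repetitions the loss is $\O(\ln r)$.

For treewidth $r$, compute a tree decomposition of width $k=\O(r\sqrt{\ln r})$ \cite{FHL}. It passes to all minors of $G$. In Phase 1, use Theorem~\ref{thm:net}(a) in place of (b), with the pieces as cells. Its construction needs only shortest path computations. The sets $\ball(Y)$ are connected, and each bag meets at most $(k+1)(s+1)$ of them. Greedy colouring from the top down therefore achieves $\chi=(k+1)(s+1)=r^{\O(1)}$.

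Each level of the recursion now takes $\O(\chi\ln n)$ rounds in expectation. A round does polynomial work and makes one recursive call, on the disjoint union of the sets of weak diameter $1$. The expected time is $n^{\O(1)}(\chi\ln n)^{\O(j)}$. This is polynomial, since $j(\ln r+\ln\ln n)=\O(\ln n)$.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

For graphs excluding $K_r$ as a minor, the optimal loss is $\Theta(\ln r)$ for both strong and weak diameter. Our absolute constants are very large, and for general minor-free graphs we claim only existence.

The question of Conroy and Filtser asks for more than Theorem~\ref{thm:main}: it asks that whole balls be padded in a partition of strong diameter. We have not proved this. An edge meets at most $r^{\O(1)}$ of the sets $S(Y)$, but a ball that is split between cells can meet arbitrarily many, so Lemma~\ref{lem:round} does not carry over. It would also be interesting to prove Theorem~\ref{thm:net}(b) without the structure theorem, as a step towards the full conjecture of \cite{DRSW}.

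\end{document}
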